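# Star-based separators in graphs with an excluded induced minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Berg, Jansen and Lamme introduced balanced separators made of few stars, and asked whether $O(\sqrt n)$ stars suffice for string graphs. We prove that they suffice whenever any fixed graph $H$ is excluded as an induced minor. Our main result is that $n^{o(1)}$ stars suffice when $H$ is planar. This proves the induced grid minor conjecture of Gartland and Lokshtanov up to a subpolynomial factor; the previous general bound was $O(\sqrt{n\log n})$. When an induced star is also excluded, we prove their conjecture in full, together with the tree-independence conjecture of Dallard et al. We also bound the treewidth of graphs excluding a planar induced minor by $O(\Delta^{13})$, where $\Delta$ is the maximum degree.

## 1. Introduction

A graph $H$ is an *induced minor* of $G$ if it can be obtained from $G$ by deleting vertices and contracting edges. Equivalently, $G$ has an *induced model* of $H$: disjoint connected sets $B_v$, for $v\in V(H)$, with an edge between $B_u$ and $B_v$ exactly when $uv\in E(H)$. In this paper, **$H$-free means having no induced minor $H$**. For example, string graphs are $H$-free when $H$ is the 1-subdivision of $K_5$. Implicit constants may depend on $H$.

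Let $\mu$ be a probability measure on $V(G)$. A set $S$ is a *$\mu$-balanced separator* if every component of $G-S$ has measure at most $1/2$. The closed neighbourhood $N[X]$ can be partitioned into $|X|$ stars. A balanced separator $N[X]$ is therefore a star-based separator of size $|X|$ in the sense of [1].

### Previous work

De Berg, Jansen and Lamme [1] obtained $O(\sqrt n)$ stars for $c$-coloured pseudo-segments and $\tilde O(n^{2/3})$ stars for string graphs. They asked for $O(\sqrt n)$ in all string graphs. Filtser, Karol, Le and Lehner [2] obtained $O(\sqrt{n\log n})$ for all $H$-free graphs. The bound $O(\sqrt n)$ is their Conjecture 2.

The central problem about these separators is the following analogue of the Grid Minor Theorem.

**Conjecture (Gartland–Lokshtanov [3]).** For planar $H$, every $H$-free graph has a balanced separator $N[X]$ with $|X|=O(1)$.

It is known for special graphs $H$; see [4]. Related polylogarithmic and subpolynomial results are known when a biclique is also excluded as an induced minor [5]. For arbitrary planar $H$, I know of no earlier bound better than that of [2].

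The *tree-independence number* of a graph is the least $k$ for which it has a tree decomposition whose bags have independence number at most $k$. Dallard et al. [6] conjectured that it is bounded for graphs excluding a planar induced minor and an induced subgraph $K_{1,d}$. Chudnovsky, Czyżewska, Pilipczuk and Rzążewski [7] proved a polylogarithmic bound.

Finally, for planar $H$, Korhonen [8] bounded the treewidth of $H$-free graphs by $2^{O(\Delta^5)}$. Hickingbotham, Illingworth, Micek and Walczak [9] improved this to $\Delta^{c_H}$, with an exponent depending on $H$.

### Results

**Theorem 1.** Let $H$ be planar. For every $H$-free graph on $n\ge3$ vertices and every $\mu$, there is a $\mu$-balanced separator $N[X]$ with
$$|X|\le 2^{O(\sqrt{\log n\,\log\log n})}.$$

**Theorem 2.** Let $H$ be any graph. For every $H$-free graph on $n$ vertices and every $\mu$, there is a $\mu$-balanced separator $N[X]$ with $|X|=O(\sqrt n)$.

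Grids need $\Omega(\sqrt n)$ stars, so these theorems give a dichotomy. In a proper induced-minor-closed class, the worst-case number of stars is $\Theta(\sqrt n)$ if the class contains all planar graphs, and $n^{o(1)}$ otherwise.

Theorem 2 answers the question of [1] and proves Conjecture 2 of [2]. With the construction in [1], it gives every string graph a distance oracle with $O(n^{3/2})$ storage, $O(\sqrt n)$ query time and additive error 2.

**Theorem 3.** For every planar $H$ and every $d$, the $H$-free graphs with no induced subgraph $K_{1,d}$ have bounded tree-independence number. In particular, they have $\mu$-balanced separators $N[X]$ with $|X|$ bounded.

This is the conjecture of [6]. By [10], Maximum Weight Independent Set is therefore solvable in polynomial time in these classes. Without the excluded star, it can be NP-hard [11].

**Theorem 4.** For planar $H$, every $H$-free graph of maximum degree $\Delta$ has treewidth $O(\Delta^{13})$.

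The constant bound in the Gartland–Lokshtanov conjecture remains open in general. I make no claim about the time needed to find the separators.

## 2. Tools

Two sets are *anticomplete* if they are disjoint and no edge joins them. We use the following results.

* **(K)** [8] For planar $H$, the treewidth of an $H$-free graph is bounded in terms of $H$ and the maximum degree.
* **(CC)** [12] A graph of treewidth $w\ge2$ has a subgraph of maximum degree at most 3 and treewidth $\Omega(w/\log^{O(1)}w)$.
* **(DO)** [13] A graph of treewidth $w\ge1$ and maximum degree $\Delta$ has a tree-partition with bags of size $O(w\Delta)$. This is a partition of the vertices indexed by a tree, in which every edge lies within a bag or between adjacent bags.
* **(DRSW)** [14, Theorem 3.1] For every $H$ there are $\varepsilon,\theta>0$ with the following property. Let $G$ be connected and $H$-free, let $\mu$ be a probability measure on it, and let $\delta\ge0$. Then either some ball of radius $11\delta$ has measure greater than $\theta$, or there are two sets of measure greater than $\varepsilon$ at distance greater than $\delta$.

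(DO) is used only for Theorem 4, and (DRSW) only for Theorem 2.

To *join* at most three vertices in a connected graph $F$ means to take the union of shortest paths in $F$ from one of them to the others. A vertex has at most three neighbours on a shortest path. Hence **every vertex of $F$ has at most six neighbours in the join**.

The next lemma is due to Bonnet, Hodor, Korhonen and Masařík [15]. We include a proof to record the exponent.

**Lemma 5.** Fix a planar $H$ and an integer $c$. Suppose the edges of an $H$-free graph can be coloured with $c$ colours so that every monochromatic component has at most $q$ vertices, where $q\ge2$. Then its treewidth is $O(q^c\log^{O(1)}q)$.

*Proof.* Let $w$ be the treewidth. We process the colours in turn, each time passing to an induced subgraph.

Contract the components of the current colour, including singletons. This loses a factor $O(q)$ in treewidth. Take a subcubic subgraph of the quotient by (CC), and choose an original edge representing each of its edges. In each contracted component, join the at most three chosen endpoints, using edges of the current colour. Keep only the vertices of these joins.

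The resulting induced subgraph contains the subcubic graph as a minor, and has degree at most six in the current colour. After $c$ rounds, the maximum degree is at most $6c$, and we have lost a factor $O(q^c\log^{O(1)}w)$ in treewidth. Now apply (K). ∎

We also need a standard cutting lemma. The proof uses the rounding of Călinescu, Karloff and Rabani [16].

**Lemma 6.** Let $Q$ have at most $n$ vertices, with nonnegative costs $c(v)$ and lengths $\lambda(v)$. Let $\Lambda>0$ satisfy $\Lambda\ge(1+\ln n)\sum_v c(v)\lambda(v)$. There is a set $Y$ of positive-length vertices, of total cost at most 1, such that any two vertices in one component of $Q-Y$ are connected in $Q$ by a path of total vertex length at most $2\Lambda$.

*Proof.* Let $d(x,v)$ be the minimum length of an $x$–$v$ path, counting both ends. Choose a uniformly random ordering of the vertices and an independent uniform $r\in[0,\Lambda]$. Say that $x$ *reaches* $v$ if $d(x,v)-\lambda(v)\le r$. Every vertex reaches itself. The *owner* of $v$ is the first $x$ that reaches it. Put $v$ in $Y$ if its owner $x$ has $d(x,v)>r$.

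The $j$-th closest vertex to $v$ can own $v$ only if it precedes the $j-1$ closer ones. It therefore puts $v$ in $Y$ with probability at most $\lambda(v)/(j\Lambda)$. So the expected cost of $Y$ is at most 1.

If $u,v\notin Y$ are adjacent, the owner of each reaches the other, so their owners coincide. Each component of $Q-Y$ thus lies within distance $\Lambda$ of one vertex. ∎

## 3. Proof of Theorem 1

We study separators consisting of $k$ stars and a $1/D$ fraction of the vertices. The main step multiplies $D$ by an arbitrary factor $R$. It multiplies $k$ by only a polylogarithmic factor, apart from an additive term polynomial in $R$.

If this step failed, the existing separators would let us divide the graph into anticomplete rooms, so that typical pairs of vertices are robustly connected by paths that cross few borders and overload no room. We first show that such a division forces $H$ as an induced minor.

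### 3.1 Parameters and layouts

Fix a planar $H$ and $n\ge3$. Put $\ell=\lceil\log_2n\rceil+1$. In this section, *polylogarithmic* means at most $\ell^{O(1)}$.

By Lemma 5, there is a polylogarithmic integer $w$ with this property: every $H$-free graph with a 29-edge-colouring whose monochromatic components have at most $60\ell+1$ vertices has treewidth less than $w$.

Let $J$ be a connected subcubic graph of polylogarithmic size and treewidth at least $10\ell w$, such as a wall. Obtain $J'$ by replacing every edge of $J$ with a path of three edges. Set
$$p=|E(J')|,\qquad \eta=\frac1{8p},\qquad \gamma=\frac\eta4,\qquad \rho=\frac\ell\gamma .$$
The numbers $p$, $1/\eta$, $1/\gamma$ and $\rho$ are polylogarithmic integers.

A *layout* of $G$ is a family of nonempty, pairwise anticomplete vertex sets called *rooms*. Rooms need not be connected. The remaining vertices are *border vertices*, and some of them are designated *light*. An *$L$-route* is a path with at most $L$ border vertices, all of them light.

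Let $\pi$ give the rooms nonnegative weights of total at most 1. For a path $P$, write $\pi(P)$ for the total weight of the rooms it meets. For a set $F$ of light vertices, define
$$\operatorname{cost}_{\pi,F}(a,b)=\min\{\pi(P):P\text{ is an $a$–$b$ $L$-route avoiding }N[F]\}.$$
If there is no such route, the cost is 1.

Put $M=(2L+3)\ell/\eta$ and $f=MpL$. A layout is *$L$-flexible for $\mu$* if
$$\mathbb E_{(a,b)\sim\mu\times\mu}\operatorname{cost}_{\pi,F}(a,b)\le\eta \tag{1}$$
for every such $\pi$ and every set $F$ of at most $f$ light vertices.

### 3.2 A flexible layout forces $H$

**Lemma 7.** An $H$-free graph $G$ on at most $n$ vertices has no $L$-flexible layout, for any $\mu$ and any integer $L\ge1$.

*Proof.* Suppose it has one.

**Step 1: a distribution on corridors.** A *corridor* $\tau$ is a union of at most $L$ light vertices and at most $L+1$ rooms. The border vertices of an $L$-route, together with the rooms it meets, form a corridor. A set $F$ *blocks* $(a,b,\tau)$ if $G[\tau\setminus N[F]]$ has no $a$–$b$ path. There are fewer than $(n+1)^{2L+3}\le e^{\eta M}$ triples $(a,b,\tau)$.

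We claim there is a randomised rule assigning a corridor $\tau$ to each pair $(a,b)$ such that, for $(a,b)\sim\mu\times\mu$:

* **(a)** each fixed room lies in $\tau$ with probability at most $2\eta$;
* **(b)** each fixed set of at most $pL$ light vertices blocks $(a,b,\tau)$ with probability at most $2\eta$.

Regard the rooms in (a) and the sets in (b) as tests, each failed when the stated event occurs. By the minimax theorem, it suffices to find, for each distribution on tests, a rule that fails a random test with probability at most $2\eta$. Let $\pi$ be the part of this distribution on rooms, and $\nu$ the part on sets.

Call a triple *fragile* if the sets blocking it have $\nu$-weight greater than $\eta$. Sample $M$ sets independently in proportion to $\nu$. A fragile triple is blocked by none of them with probability at most $e^{-\eta M}$. Hence some choice blocks all fragile triples. Its union $F$ also blocks them, and $|F|\le f$. If $\nu=0$, take $F=\varnothing$.

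Assign to $(a,b)$ the corridor of a route attaining $\operatorname{cost}_{\pi,F}(a,b)$, or the empty corridor if there is no route. In the first case the triple is not fragile. In both cases it fails a random test with probability at most $\operatorname{cost}_{\pi,F}(a,b)+\eta$. The claim follows from (1).

**Step 2: sampling paths.** We map the subdivided graph $J'$ into $G$ at random, in the manner of Korhonen and Lokshtanov [17]. Choose independent vertices $a_x\sim\mu$ for $x\in V(J')$. For each edge $e=xy$, apply the rule to $(a_x,a_y)$ with fresh randomness, obtaining $\tau_e$.

Let $F_e$ consist of the border vertices of all $\tau_{e'}$ such that $e'$ shares no end with $e$. Then $|F_e|\le pL$, and $F_e$ is independent of $(a_x,a_y,\tau_e)$. By (b), the probability that some $F_e$ blocks the triple of $e$ is at most $2\eta p=1/4$.

Partition $E(J')$ into five matchings. Within a matching the corridors are independent. By (a), a given room lies in at least $\ell$ corridors of a given matching with probability at most $(2\eta p)^\ell=4^{-\ell}$.

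Since $1/4+5n4^{-\ell}<1$, we can avoid all these events. For each $e=xy$, choose an $a_x$–$a_y$ path $P_e$ in $\tau_e\setminus N[F_e]$. Then:

* **(i)** if $e,e'$ share no end, no border vertex of $P_e$ lies on $P_{e'}$ or has a neighbour on it;
* **(ii)** each room meets at most $5\ell$ of the paths.

**Step 3: bounding the degrees of border vertices.** For $x\in V(J)$, let $U_x$ be the union of the sets $V(P_e)$ over the edges $e$ of $J'$ at $x$. This set is connected.

For $xy\in E(J)$, let $e$ be the middle edge of its subdivision. Let $I_{xy}=I_{yx}$ be a shortest path in $G[V(P_e)]$ between $N[U_x]$ and $N[U_y]$. This path is induced. Its only vertex in $N[U_x]$ is an end $q_{xy}$, and its only vertex in $N[U_y]$ is an end $q_{yx}$. These ends may coincide.

Let $T_x$ join the at most three vertices $q_{xy}$ in the connected graph $G[U_x\cup\{q_{xy}:xy\in E(J)\}]$. Let $G'$ be the subgraph induced by all the $T_x$ and $I_{xy}$. Every vertex of $G'$ lies in some $T_x\cap U_x$ or some $I_{xy}$.

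Consider a border vertex $v$ of $G'$.

* If $v\in T_x\cap U_x$, then by (i) each of its neighbours lies in $T_x\cap U_x$ or in some $I_{xy}$. In the latter case the neighbour is $q_{xy}$. So all its neighbours lie in $T_x$, and there are at most six.
* If $v\in I_{xy}$, then by (i) its neighbours lie in $I_{xy}$, $T_x\cap U_x$ or $T_y\cap U_y$. At most two lie in $I_{xy}$. If any lies in $U_x$, then $v=q_{xy}$, so at most six lie in $T_x$. The same holds for $y$.

Thus border vertices have degree at most 14 in $G'$.

**Step 4: bounding the remaining degrees.** For each room $C$, contract each component of $G'[C\cap V(G')]$ to a *room node*. Call the resulting graph $\Gamma$. Room nodes are pairwise nonadjacent, and border vertices still have degree at most 14.

For $x\in V(J)$, let $B_x$ consist of the image of $T_x\cup\bigcup_yI_{xy}$ and all room nodes adjacent to that image. It is connected, and it meets $B_y$ whenever $xy\in E(J)$.

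By (i), each node of $B_x$ contains a vertex of some $P_e$, where $e$ lies in the subdivision of an edge of $J$ at $x$. Each $e$ arises in this way for two vertices $x$. A room node meets at most $5\ell$ paths by (ii), and a border vertex meets at most three by (i). Hence each node lies in at most $10\ell$ sets $B_x$.

Choose $b_{xy}=b_{yx}\in B_x\cap B_y$ for each edge of $J$. Let $B'_x$ join the nodes $b_{xy}$ in $\Gamma[B_x]$, and put $\Gamma'=\Gamma[\bigcup_xB'_x]$. A room node with a neighbour in $B'_x$ belongs to $B_x$, so it has at most six neighbours in $B'_x$. Its degree in $\Gamma'$ is therefore at most $60\ell$.

By Vizing's theorem, properly colour the edges between border vertices with 15 colours. Use 14 further colours on the other edges, with no colour repeated at a border vertex. Every monochromatic component is a star with at most $60\ell+1$ vertices. As $\Gamma'$ is an induced minor of $G$, it is $H$-free, so $\operatorname{tw}(\Gamma')<w$.

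In a tree decomposition of $\Gamma'$, replace each bag by the set of $x$ for which $B'_x$ meets it. This is a tree decomposition of $J$. Hence
$$\operatorname{tw}(J)+1\le10\ell(\operatorname{tw}(\Gamma')+1)\le10\ell w,$$
contrary to the choice of $J$. ∎

### 3.3 Amplification

Let $\mathsf S(k,D)$ be the following statement.

> For every $H$-free graph $G$ on at most $n$ vertices, every probability measure $\mu$, and all nonnegative vertex weights $\omega$, there are sets $X,W$ with $|X|\le k$ and $\omega(W)\le\omega(V(G))/D$ such that every component of $G-N[X]-W$ has measure at most $1-\gamma$.

Taking $W=V(G)$ proves $\mathsf S(1,1)$.

**Lemma 8.** There is $c=c(H)$ such that, for all real $k,D\ge1$ and every integer $R\ge1$,
$$\mathsf S(k,D)\ \Longrightarrow\ \mathsf S\bigl(\ell^c(k+R^6),\,RD\bigr).$$

*Proof.* Put
$$\Lambda=2\rho R\ell,\qquad L=4\Lambda,\qquad t=40\rho\Lambda/\eta .$$
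Define $f$ from $L$ as in Section 3.1, and let
$$K=\frac{2kt}{\rho R}+k+t^2(2f+\ell)^2 .$$
Both $t/R$ and $f/R^2$ are polylogarithmic, so $K\le\ell^c(k+R^6)$ for a suitable $c$.

Suppose $(G,\mu,\omega)$ violates $\mathsf S(K,RD)$. Then $\omega\ne0$, and we scale it so that $\omega(V(G))=RD$. Thus:

> **(∗)** If $|X|\le K$ and $\omega(W)\le1$, then $G-N[X]-W$ has a component of measure greater than $1-\gamma$.

**The process.** We refine a layout for $t$ rounds. Each room is either *ordinary* or a *hub*. The vertices of hubs are called *centres*. A border vertex is light if it is adjacent to at most $\sqrt k$ current centres, and *heavy* otherwise. Each room $C$ has a charge $m(C)$, which is zero when the room is created. We also maintain a set $F^*$.

Initially, $V(G)$ is a single ordinary room and $F^*=\varnothing$.

In round $s$, Lemma 7 provides $\pi_s$ and $F_s$ violating (1) for the current layout. Add $F_s$ to $F^*$, and add $\pi_s(C)$ to the charge of each current room $C$. Then *split* every ordinary room $C$ whose charge is at least 1, as follows.

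Apply $\mathsf S(k,D)$ to $G_C=G[C\setminus N[F^*]]$, with the uniform measure and the weights $\omega$. This gives sets $X_C,W_C$; take both empty if $G_C$ is empty. Replace $C$ by:

* the hub $X_C$, if it is nonempty;
* the components of $G_C-N[X_C]-W_C$, as ordinary rooms.

The rooms remain pairwise anticomplete. All other vertices of $C$ become border vertices.

Assign each vertex of $N_{G_C}[X_C]\setminus X_C$ to an adjacent centre in $X_C$. A centre and the vertices assigned to it form its *star*. Call the vertices of $W_C\setminus N[X_C]$ *plain*. Every border vertex is thus in a star, plain, or in $N[F^*]$.

We record four facts about the process.

1. The total charge, over all rooms ever created, is at most $t$. So there are at most $t$ splits and at most $kt$ centres. Every ordinary room has charge less than 2.
2. A split shrinks ordinary rooms by a factor of at least $1/(1-\gamma)$. So each vertex belongs to at most $1+(\ln n)/\gamma\le\rho$ ordinary rooms over the whole process.
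3. The plain vertices have total weight at most $\sum_{C\text{ split}}\omega(C)/D\le\rho R$.
4. The sets of border vertices, centres and heavy vertices only grow.

We now find paths in the final layout that contradict the choice of the pairs $(\pi_s,F_s)$.

**Removing unusable vertices.** Let $Z$ consist of $N[F^*]$, all heavy vertices, and all stars whose centres lie in $N[F^*]$. We claim that at most $K/2$ vertices dominate $Z$.

First, $|F^*|\le tf$. Each vertex of $F^*$ was light when it was added, and centres created afterwards avoid its neighbourhood. So at most $tf\sqrt k$ centres lie in $N[F^*]$.

Each heavy vertex is adjacent to more than a $1/(t\sqrt k)$ fraction of the centres. By random sampling, some $\lceil t\sqrt k\ln n\rceil\le t\ell\sqrt k$ centres dominate all heavy vertices.

The total is at most
$$t(2f+\ell)\sqrt k\le\tfrac12\bigl(k+t^2(2f+\ell)^2\bigr)\le K/2 .$$

**Finding paths with few border vertices.** If a star has a vertex outside $Z$, its centre is outside $Z$ too, since only border vertices can be heavy. We may therefore obtain a graph $Q$ from $G-Z$ by contracting what remains of each star. Assign costs and lengths as follows.

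| Node of $Q$ | Cost | Length |
|---|---|---|
| star with centre in hub $C$ | $2/K$ | $1+m(C)$ |
| plain vertex $v$ | $\omega(v)$ | $1$ |
| vertex of an ordinary room | $0$ | $0$ |

Each hub arose from an ordinary room of charge at least 1. Hence $\sum_{C\text{ hub}}(1+m(C))\le t$. The sum of cost times length is therefore at most $2kt/K+\rho R\le2\rho R$.

Lemma 6 applies with our $\Lambda$. Its set $Y$ consists of at most $K/2$ stars and of plain vertices of total weight at most 1. By (∗), deleting $Z$ and the vertices represented by $Y$ leaves a component $U$ with $\mu(U)>1-\gamma$.

For $a,b\in U$, take a path of length at most $2\Lambda$ between their nodes in $Q$. Lift it to an $a$–$b$ path $P_{ab}$ in $G-Z$, using at most the centre and two other vertices of each star. It has at most $4\Lambda=L$ border vertices, none heavy. By fact 4, $P_{ab}$ was an $L$-route avoiding $N[F_s]$ in *every* round $s$.

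**Counting charge.** Pairs outside $U\times U$ have measure less than $2\gamma=\eta/2$, and all costs are at most 1. Since $(\pi_s,F_s)$ violates (1),
$$\sum_{a,b\in U}\mu(a)\mu(b)\,\pi_s(P_{ab})>\eta/2\qquad\text{for every }s .$$
So some $P=P_{ab}$ satisfies
$$\sum_{s=1}^t\pi_s(P)>t\eta/2=20\rho\Lambda. \tag{2}$$

The left side of (2) is the total charge of all rooms, past or present, that meet $P$. Hubs contribute at most $2\Lambda$, by the choice of lengths.

The path $P$ consists of at most $4\Lambda$ border vertices and at most $4\Lambda+1$ subpaths inside final rooms. Any room that meets one of these subpaths contains it. By fact 2, $P$ meets at most $\rho(8\Lambda+1)$ ordinary rooms, each of charge less than 2.

The total charge is at most $2\Lambda+2\rho(8\Lambda+1)\le20\rho\Lambda$, contradicting (2). ∎

### 3.4 Completing the proof

Start from $\mathsf S(1,1)$ and apply Lemma 8 repeatedly. By induction, $\mathsf S((2\ell^c)^iR^6,R^i)$ holds for all $i\ge0$. Choose
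$$R=\bigl\lceil2^{\sqrt{\ell\log_2\ell}}\bigr\rceil,\qquad i=\bigl\lceil\sqrt{\ell/\log_2\ell}\,\bigr\rceil .$$
Then $R^i>n$, so taking $\omega\equiv1$ forces $W=\varnothing$. Thus deleting $2^{O(\sqrt{\ell\log\ell})}$ closed neighbourhoods leaves components of measure at most $1-\gamma$.

While a component of measure greater than $1/2$ remains, repeat inside it with the conditional measure. At most $1/\gamma$ rounds are needed, and $1/\gamma$ is polylogarithmic. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Let $H$ be any graph, with $h$ vertices. The key is a bound that is linear in the radius and independent of $n$. Its proof maintains a partial model of $H$, as in the separator arguments of [18] and [2].

**Lemma 9.** Let $G$ be $H$-free, $\mu$ a probability measure, and $D\ge1$ an integer. There is a set $X$ with $|X|\le3h^2D$ such that every ball of radius $D$ in $G-N[X]$ has measure at most $1/2$.

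*Proof.* Let $T(X)$ be the set of vertices of $G-N[X]$ whose radius-$D$ ball in that graph has measure greater than $1/2$. Enlarging $X$ can only shrink $T(X)$.

Consider induced models $(B_v)_{v\in I}$ of induced subgraphs $H[I]$, with all $|B_v|\le3hD$. The empty model is allowed. Write $X=\bigcup_vB_v$. Choose a model minimising $|T(X)|$ and, subject to that, $|I|$. Suppose for a contradiction that there is a vertex $t\in T(X)$.

Fix $v\in I$, and put $G_v=G-N[X\setminus B_v]$. By minimality, there is $a\in T(X\setminus B_v)\setminus T(X)$. The radius-$D$ ball around $a$ in $G_v$ meets $N[B_v]$, since otherwise $a\in T(X)$. It also meets the radius-$D$ ball around $t$ in $G_v$, since both have measure greater than $1/2$.

So a shortest path $P_v$ in $G_v$ from $t$ to $N[B_v]$ has at most $3D$ edges. Since $t\notin N[B_v]$, this path is disjoint from $B_v$. It has a neighbour in $B_v$ and is anticomplete to every other set of the model.

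As $G$ is $H$-free, there is $u\in V(H)\setminus I$. Put
$$B_u=\{t\}\cup\bigcup_{v\in I,\ uv\in E(H)}V(P_v).$$
This set is connected, has at most $3hD$ vertices, and extends the model to $H[I\cup\{u\}]$. But $T(X\cup B_u)\subseteq T(X)\setminus\{t\}$, a contradiction. ∎

*Proof of Theorem 2.* Take $\varepsilon,\theta$ from (DRSW). Put $\delta=\lceil\sqrt n\rceil$ and $r=11\delta$.

While the current graph has a radius-$r$ ball $B$ with $\mu(B)>\theta/2$, apply Lemma 9 with $D=2r$ and with $\mu$ conditioned on $B$. Delete the resulting neighbourhoods.

Before this deletion, all pairs in $B\times B$ are at distance at most $2r$. Afterwards, at most half of them by measure are. So the $\mu\times\mu$-measure of surviving pairs at distance at most $2r$ falls by at least $\theta^2/8$. This phase has at most $8/\theta^2$ rounds and uses $O(\sqrt n)$ stars.

Now suppose a component $C$ has measure greater than $1/2$. Its radius-$r$ balls have conditional measure at most $\theta$. By (DRSW), it contains sets $A,B$ of conditional measure greater than $\varepsilon$ at distance greater than $\delta$.

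One of the layers at distance $1,\ldots,\delta$ from $A$ has at most $\sqrt n$ vertices. Deleting it separates $A$ from $B$, so every resulting component has measure at most $(1-\varepsilon)\mu(C)$. Deletions only shrink balls, so we can repeat. At most $\lceil1/\varepsilon\rceil$ rounds are needed. Add the vertices of these layers to $X$. ∎

## 5. Proof of Theorem 3

The following lemma does not require $H$ to be planar. It adapts the geodesic decompositions of minor-free graphs used in [19].

**Lemma 10.** For every $H$ and $d$ there is $c$ such that every $H$-free graph $G$ with no induced $K_{1,d}$ has a vertex colouring with $c$ colours in which every monochromatic component has independence number at most $c$.

*Proof.* We partition $V(G)$ into sets $S_1,S_2,\ldots$. At step $j$, choose a component $C_j$ of $G-\bigcup_{i<j}S_i$ and a root $r_j\in C_j$. Let $I_j$ be the set of $i<j$ such that $S_i$ has a neighbour in $C_j$.

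For each $i\in I_j$, choose $z_{ij}\in S_i$ with a neighbour in $C_j$, and a maximal independent subset of $N(z_{ij})\cap C_j$. This subset has fewer than $d$ vertices. Let $T_j$ consist of $r_j$ and shortest paths in $C_j$ from $r_j$ to all vertices of these subsets. Put $S_j=N[T_j]\cap C_j$.

For $j<k$, either $C_k\subseteq C_j\setminus S_j$, or $C_k$ is anticomplete to $C_j$. So the connected sets $T_j$ are pairwise anticomplete. Each $z_{ij}$ lies in none of them, and has neighbours in $T_i$ and $T_j$. By maximality of the independent subsets,
$$N(z_{ij})\cap C_j\subseteq S_j. \tag{3}$$

**Claim.** There is $m=m(H,d)$ with $|I_k|<m$ for all $k$.

If $i<j$ lie in $I_k$, then $C_k\subseteq C_j$. Hence $i\in I_j$, so $z_{ij}$ is defined and $C_j\subseteq C_i\setminus S_i$.

Suppose $I_k$ is sufficiently large. Ramsey's theorem gives a large subset of it on which the following depend only on the relative order of the indices: whether $z_{ab}$ has a neighbour in $T_e$, and whether $z_{ab}$ is adjacent to $z_{eg}$. We work within this subset.

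The vertex $z_{ab}$ has no neighbour in $T_e$ for $e\notin\{a,b\}$. Otherwise, by homogeneity, some such vertex would have neighbours in $d$ pairwise anticomplete sets, giving an induced $K_{1,d}$.

Next, $z_{ab}$ and $z_{eg}$ are nonadjacent whenever the four indices are distinct. There are three cases.

* *Separated pairs, $a<b<e<g$.* This follows from (3), because $z_{eg}\in C_e\subseteq C_b\setminus S_b$.
* *Nested pairs, $a<e<g<b$.* Otherwise, a pair enclosing $d$ mutually separated pairs would give an induced $K_{1,d}$.
* *Crossing pairs, $a<e<b<g$.* Otherwise, a pair crossing $d$ mutually nested pairs would give an induced $K_{1,d}$.

Thus two of the objects $T_a$ and $z_{ab}$ can be adjacent only if they share an index.

Subdivide every edge of $H$ twice, and identify the vertices of the resulting graph with distinct indices. Treat the subscripts of $z$ as unordered. Start with $B_u=T_u$ for $u\in V(H)$. For each subdivided edge $u,a,b,v$, add $z_{ua}$, $T_a$ and $z_{ab}$ to $B_u$, and add $T_b$ and $z_{bv}$ to $B_v$. These sets form an induced model of $H$. This contradiction proves the claim.

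By the claim, the sets $S_j$ can be greedily coloured with $m$ colours so that adjacent sets get different colours. Colour $v\in S_j$ by the colour of $S_j$ and the parity of its distance from $r_j$ in $C_j$.

A monochromatic component then lies in one $S_j$, at a single distance from $r_j$. The set $T_j$ is a union of at most $md$ shortest paths from $r_j$, so at most $3md$ of its vertices dominate this component. The component therefore has independence number at most $3md^2$. ∎

*Proof of Theorem 3.* Call the monochromatic components from Lemma 10 *parts*, and contract them to obtain a graph $Q$. Parts of one colour are anticomplete, so each vertex of $G$ has neighbours in at most $cd$ parts.

Let $Q'$ be any subcubic subgraph of $Q$. Choose an edge of $G$ representing each edge of $Q'$. Within each part, join the at most three chosen endpoints. An induced path in a part has at most $2c$ vertices, so each join has at most $4c$ vertices.

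The joins induce a subgraph of $G$ with maximum degree at most $4c^2d$ that contains $Q'$ as a minor. By (K), the treewidth of $Q'$ is bounded in terms of $H$ and $d$. By (CC), so is the treewidth of $Q$.

Replace each node in a tree decomposition of $Q$ by its part. The resulting bags have independence number at most $c(\operatorname{tw}(Q)+1)$, which proves the first assertion. Some bag of any tree decomposition is a $\mu$-balanced separator, and a maximal independent subset of that bag dominates it. This proves the second. ∎

## 6. Proof of Theorem 4

A graph of treewidth $w\ge1$ and maximum degree $\Delta$ has a 2-edge-colouring whose monochromatic components have $O(w\Delta^2)$ vertices. To see this, root the tree-partition from (DO), and colour each edge by the parity of the smaller depth of its ends. Each monochromatic component lies in the closed neighbourhood of one bag.

Apply this to an $H$-free graph $G$ of treewidth $w\ge1$. Treewidth is at most a constant times the size needed for balanced separators over all measures. So Theorem 1 shows that every $s$-vertex subgraph of $G$ has treewidth $O(\Delta s^{o(1)})$. Each monochromatic component therefore has treewidth $O(\Delta(w\Delta)^{o(1)})$.

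Apply the same colouring again inside each monochromatic component. This gives a 4-edge-colouring of $G$ whose monochromatic components have $O(\Delta^3(w\Delta)^{o(1)})$ vertices. By Lemma 5,
$$w=O\bigl(\Delta^{12}(w\Delta)^{o(1)}\bigr),$$
where $o(1)$ tends to zero as $w\Delta\to\infty$. Hence $w=O(\Delta^{13})$. ∎
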